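\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\bU}{\overline U}
\newcommand{\bv}{\overline v}
\newcommand{\bu}{\overline u}
\newcommand{\hQ}{\widehat Q}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}

\title[Non-convex Riemann solutions of arbitrary strength]{Convergence to Sonic Shocks with Attached Rarefactions of Arbitrary Strength for the 1D Non-convex Viscoelastic System}
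\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{$a$-contraction with shift; asymptotic behavior; non-convex stress; sonic shock; large amplitude}

\begin{document}

\begin{abstract}
We prove the time-asymptotic stability of Riemann solutions of arbitrary amplitude for the one-dimensional viscous $p$-system with a hardening stress, which is concave below an inflection point and convex above it. The viscosity may be any smooth positive function of the strain. The wave in each family may be a rarefaction, a shock, or a sonic shock with an attached rarefaction. We leave out only the Riemann solutions whose middle state lies exactly at the inflection point. If the initial data are $H^1$-close to the viscous wave pattern, taken at a sufficiently late stage, then the solution converges uniformly to the pattern, up to dynamical shifts of the shocks. No zero-mass condition, spatial weight or spectral hypothesis is needed. The proof is an $a$-contraction argument in which, inside each shock layer, the relative entropy is almost entirely replaced by an energy of the Rankine--Hugoniot fluxes.
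\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
We study the Cauchy problem for the viscous $p$-system
\begin{equation}\label{eq:sys}
\begin{aligned}
&v_t-u_x=0,\qquad t>0,\quad x\in\R,\\
&u_t-\sigma(v)_x=(\nu(v)u_x)_x,
\end{aligned}
\end{equation}
for $U=(v,u)$, with initial data
\begin{equation}\label{eq:data}
U(0,x)=U_0(x)\to U_\pm=(v_\pm,u_\pm)\quad\text{as }x\to\pm\infty .
\end{equation}
The stress $\sigma$ and the viscosity $\nu$ are smooth on an open interval $I$, and for some $v_*\in I$,
\begin{equation}\label{eq:hard}
\sigma'>0,\qquad \nu>0,\qquad (v-v_*)\,\sigma''(v)>0\quad\text{for }v\ne v_* .
\end{equation}
The model case is the hardening viscoelastic material $\sigma(v)=v+v^3$, $\nu=1$. The choice $\sigma=-p$, $\nu(v)=1/v$ gives the barotropic Navier--Stokes equations in Lagrangian coordinates, for a pressure that changes from convex to concave.

The characteristic speeds are $\pm c(v)$ with $c=\sqrt{\sigma'}$, and genuine nonlinearity fails at $v_*$. The admissible solution of the inviscid Riemann problem \cite{W,Liu} consists of a backward wave from $U_-$ to a middle state $U_m=(v_m,u_m)$, and a forward wave from $U_m$ to $U_+$. The forward wave has two parts, either of which may be absent.

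The first part is a shock from $U_m$ to a state $U_2^\sharp=(v_2^\sharp,u_2^\sharp)$. Its speed $s_2>0$ satisfies
\begin{equation}\label{eq:RH}
u_2^\sharp-u_m=-s_2(v_2^\sharp-v_m),\qquad
s_2^2=\frac{\sigma(v_2^\sharp)-\sigma(v_m)}{v_2^\sharp-v_m}\le\frac{\sigma(v)-\sigma(v_m)}{v-v_m}
\end{equation}
for all $v$ between $v_m$ and $v_2^\sharp$. It has a viscous profile $U_2^S(x-s_2t)$. The shock is called \emph{sonic} if $s_2=c(v_2^\sharp)$.

The second part is a rarefaction $U_2^r(x/t)$ from $U_2^\sharp$ to $U_+$, given by
\begin{equation}\label{eq:fan}
c(v_2^r(\mu))=\mu,\qquad u_2^r(\mu)=u_2^\sharp-\int_{v_2^\sharp}^{v_2^r(\mu)}c(v)\,dv,\qquad c(v_2^\sharp)\le\mu\le c(v_+),
\end{equation}
and constant outside this range of $\mu$. If both parts are present, then the shock is sonic, so the fan stays attached to it for all time.

The backward wave is the mirror image of a forward wave under
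\begin{equation}\label{eq:mirror}
(v,u)(t,x)\mapsto(v,-u)(t,-x).
\end{equation}
We denote its ingredients by $s_1<0$, $U_1^\sharp$, $U_1^S$, $U_1^r$. For an absent shock we set $U_i^S\equiv U_i^\sharp=U_m$, $s_i=0$, $X_i=0$. For an absent rarefaction we set $U_i^r\equiv U_i^\sharp$.

\subsection{Main result}
Let $\bU(t,x)$ be the smooth wave pattern defined in \eqref{eq:ansatz}. It represents the Riemann solution at time $t+T$, where each shock is replaced by its viscous profile shifted by $X_i(t)$, and the corners of each fan are rounded. Since $X_i(0)=0$, the function $\bU(0,\cdot)$ depends only on the Riemann solution and on $T$.

\begin{theorem}\label{thm:main}
Assume \eqref{eq:hard}, and fix any Riemann solution as above with $v_m\neq v_*$. There exist positive constants $\e_0$, $T_0$, $C_0$ with the following property. If $T\ge T_0$ and
\[
\|U_0-\bU(0,\cdot)\|_{H^1(\R)}\le\e_0,
\]
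then \eqref{eq:sys}--\eqref{eq:data} has a unique global solution, and there are $C^1$ shifts $X_1,X_2$ such that $U-\bU\in C([0,\infty);H^1(\R))$ and
\begin{equation}\label{eq:mainest}
\begin{aligned}
\sup_{t\ge0}\|U-\bU\|_{H^1}^2&+\int_0^\infty\Big(\|(U-\bU)_x\|_{L^2}^2+\|(u-\bu)_{xx}\|_{L^2}^2+\dot X_1^2+\dot X_2^2\Big)dt\\
&\le C_0\big(\|U_0-\bU(0,\cdot)\|_{H^1}^2+T^{-1/10}\big).
\end{aligned}
\end{equation}
Moreover, as $t\to\infty$,
\begin{equation}\label{eq:conv}
\sup_{x\in\R}\Big|U(t,x)-U_m-\sum_{i=1}^2\Big(U_i^S\big(x-s_i(t+T)-X_i(t)\big)-U_m+U_i^r\Big(\frac xt\Big)-U_i^\sharp\Big)\Big|\to0,
\end{equation}
and $\dot X_i(t)\to0$, $X_i(t)/\sqrt t\to0$.
\end{theorem}

For a single family with a weak or absent rarefaction, the parameter $T$ can be eliminated.

\begin{corollary}\label{cor:main}
Assume \eqref{eq:hard}. Let $U^S(x-st)$ be a forward viscous shock of any strength, from $U_-$ to $U^\sharp$. There exist $\e_*,\delta_*>0$ with the following property. Suppose that either $U_+=U^\sharp$, or the shock is sonic and $U^\sharp$ is joined to $U_+$ by a forward rarefaction $U^r$ with $|U_+-U^\sharp|\le\delta_*$. If
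\[
\|U_0-U^S\|_{L^2(\R_-)}+\|U_0-U^S-(U_+-U^\sharp)\|_{L^2(\R_+)}+\|(U_0-U^S)_x\|_{L^2(\R)}\le\e_*,
\]
then the solution is global, and for a shift with $\dot X(t)\to0$,
\[
\lim_{t\to\infty}\sup_{x\in\R}\big|U(t,x)-U^S(x-st-X(t))-U^r(x/t)+U^\sharp\big|=0 .
\]
\end{corollary}

\begin{remark}
\begin{enumerate}
\item In Theorem \ref{thm:main} none of the four possible waves has to be weak, and no relation between their strengths is imposed. The constants $\e_0,T_0,C_0$ depend on the Riemann solution.
\item The condition $T\ge T_0$ means that the two families start far apart and that the fans start wide. It corresponds to the large initial distance $\beta$ between the shock and the boundary in \cite{HKKKO}.
\item We do not treat the exceptional case $v_m=v_*$, in which the fans start at the inflection point. We also do not treat softening stresses, for which the last inequality in \eqref{eq:hard} is reversed, or large perturbations. We do not claim that the shifts converge.
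\end{enumerate}
\end{remark}

\subsection{Related results}
The stability of shock profiles of \eqref{eq:sys} with non-convex stress was first studied by Kawashima and Matsumura \cite{KM}. Sonic profiles and other classes of stresses were treated by Nishihara \cite{N}, Mei and Nishihara \cite{MeN}, and Matsumura and Mei \cite{MM}. These works use anti-derivatives, hence perturbations of zero mass, and they restrict the strength of the shock. Fries \cite{Fr} considered weak non-sonic shocks of non-convex modes in general systems. Howard and Zumbrun \cite{HZ} constructed an Evans function for sonic shocks, and large viscoelastic shocks were studied numerically in \cite{BLZ}.

For a convex pressure, shocks of any strength are stable under zero-mass perturbations, by Vasseur and Yao \cite{VY} and He and Huang \cite{HH}. See also the recent preprints \cite{P1,P2} on single gas shocks of arbitrary strength. The superposition of a weak shock and a weak rarefaction was settled by Kang, Vasseur and Wang \cite{KVW}, using the method of $a$-contraction with shifts \cite{KV}. Han, Kang, Kim, Kim and Oh \cite{HKKKO} added a large degenerate boundary layer to this pattern for the inflow problem.

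The stability of a sonic shock with an attached rarefaction was posed as an open problem in Matsumura's survey \cite{M}. Huang, Wang and Zhang \cite{HWZ1} solved it for the scalar equation with cubic flux and a weak rarefaction. Hu and Song \cite{HS} extended this to Cattaneo's law, and Kang, Kwon and Shim \cite{KK} studied large perturbations in the scalar case. For the non-convex viscoelastic system, the closest work is the recent paper of Huang, Wang and Zhang \cite{HWZ2}. There the shock and the rarefaction belong to different families, so they separate at a linear rate.

As far as we know, no earlier result for a system covers a sonic shock of arbitrary strength with an attached rarefaction. Corollary \ref{cor:main} is the counterpart for \eqref{eq:sys} of the scalar theorem of \cite{HWZ1}. Theorem \ref{thm:main} allows, in addition, strong rarefactions and waves in both families.

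\subsection{Ideas of proof}
Our starting point is the strategy of \cite{HKKKO}. There, a large degenerate boundary layer, the rarefaction attached to it, and a shifted shock are handled by one weighted relative entropy. The layer contributes a term of good sign, and its slowly decaying interaction with the fan is estimated separately. The tail of a sonic shock solves the same type of ODE as this layer, and it has the same sign and the same algebraic decay. We therefore regard the core of each shock as a boundary, and treat the regions outside the cores in the manner of \cite{HKKKO,MN01}.

In \cite{HKKKO} the shock is weak, and a Poincar\'e inequality controls its core. For a strong shock we argue differently. We make the weight $a$ very small in the core, and estimate there the fluxes
\[
P=u+sv+\mathrm{const},\qquad Q=s\big(u-\nu(v)v_x\big)+\sigma(v)+\mathrm{const}.
\]
They vanish on every translate of the profile. They also solve the same type of system as the anti-derivatives, but require no zero-mass condition. Where $c>s$ we use the multiplier $P^2+Q^2/c^2$, which is the one applied to anti-derivatives in \cite{VY,HH}. Where $c<s$ we freeze $c$ at the value $s$, and use as weight the reciprocal of the viscous flux of the profile. This is a weight of the kind introduced for scalar laws in \cite{MN94}. It yields a positive form regardless of the sign of $\sigma''$.

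The main point is to join the flux energy to the relative entropy. We use monotone weights to gain from transport, as in \cite{Go}. On the side facing the middle state, one characteristic family enters the shock and the other leaves it. We exchange the two energies slowly there, and the difference of their fluxes turns out to be positive in \emph{both} families; see \eqref{eq:exchange}. This is what permits two strong shocks. On the outer side, the weight $a$ has to overtake the weight of the flux energy. It also has to grow slowly enough for the shift to act harmlessly on the algebraic tail. Both requirements are met in Lemma \ref{lem:leading}.

Finally, we do not shift the fan with the shock, unlike \cite{HWZ1}. We leave a gap of width $(t+T)^{3/5}$ between them, which the shift never closes.

Section \ref{sec:pre} describes the waves and the flux variables. Section \ref{sec:3} states the a priori estimate, which is proved in Sections \ref{sec:4} and \ref{sec:5}. The appendices contain the continuation argument and the passage to the limit $t\to\infty$.

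\section{Preliminaries}\label{sec:pre}
The change $(v,u)\mapsto(-v,-u)$ replaces $\sigma(v),\nu(v)$ by $-\sigma(-v),\nu(-v)$ and preserves \eqref{eq:hard}. So we assume $v_m<v_*$. Since \eqref{eq:sys} is invariant under \eqref{eq:mirror}, we describe only the forward wave and drop the index $2$. Every object attached to the backward wave is defined by reflection.

\subsection{Viscous shock wave}
The profile $U^S=(v^S,u^S)(\xi)$ solves
\begin{equation}\label{eq:profile}
u^S-u_m=-s(v^S-v_m),\qquad s\,\nu(v^S)(v^S)'=f(v^S),
\end{equation}
where $f(v):=\sigma(v)-\sigma(v_m)-s^2(v-v_m)$. When written without argument, $c$ and $\nu$ stand for the functions $c(v^S(\xi))$ and $\nu(v^S(\xi))$ of $\xi$. We set
\[
g:=(v^S)',\qquad G:=\nu g,\qquad \alpha:=1-\frac{c^2}{s^2},\qquad b:=\frac{s\alpha}{\nu}.
\]

\begin{lemma}\label{lem:shock}
The profile exists, and it can be centered so that the following hold for some $\gamma,C>0$.
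\begin{enumerate}
\item $g>0$, $G'=-bG$, and $|g'|+|g''|+|(c^2)'|+|\nu_\xi|\le Cg$.
\item $c=s$ at $\xi=0$. For $\xi\le0$ we have $(c^2)'<0$ and $g+|v^S-v_m|\le Ce^{-2\gamma|\xi|}$. For $\xi>0$ we have $0<\alpha<1$.
\item If the shock is not sonic, then $b$ has a positive limit and $g$ decays exponentially as $\xi\to+\infty$. If it is sonic, then $v^\sharp>v_*$, and for large $\xi$ the quantities $g$, $b$, $(c^2)'$ are comparable to $\xi^{-2}$, $\xi^{-1}$, $g$, respectively.
\end{enumerate}
In both cases $g\le C(1+|\xi|)^{-2}$, $|v^S-v^\sharp|\le C(1+\xi)^{-1}$ for $\xi\ge0$, and $g/b\to0$ as $\xi\to+\infty$.
\end{lemma}

\begin{proof}
Since $\sigma$ is strictly concave below $v_*$, \eqref{eq:RH} forces $v^\sharp>v_m$. It then says that $f\ge0$ on $[v_m,v^\sharp]$, with $f=0$ at both ends. The function $f'=\sigma'-s^2$ decreases strictly below $v_*$ and increases strictly above it. Hence there is $v^0\in(v_m,v^\sharp)$ with $v^0<v_*$ such that $f'>0$ on $[v_m,v^0)$ and $f'<0$ on $(v^0,v^\sharp)$. In particular $f>0$ on $(v_m,v^\sharp)$, so an increasing solution of \eqref{eq:profile} exists. We center it by $v^S(0)=v^0$.

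Differentiating \eqref{eq:profile} gives $sG'=(c^2-s^2)g$, which is $G'=-bG$. The rest of (1) holds because $g$, $c^2$, $\nu$ are smooth functions of $v^S$. Part (2) follows from the sign of $f'$ and from $(c^2)'=\sigma''(v^S)g$. If $f'(v^\sharp)<0$, then $v^\sharp$ is a simple zero of $f$. If $f'(v^\sharp)=0$, then $v^\sharp>v_*$ and $f''(v^\sharp)>0$, so the zero is exactly double and $v^\sharp-v^S$ is comparable to $\xi^{-1}$. This gives (3).
\end{proof}

\subsection{Rarefaction wave}
Throughout the paper,
\[
\tau:=t+T,\qquad \ell:=\tau^{3/5}.
\]
Suppose that the rarefaction is present, and put $\lambda^-:=c(v^\sharp)<\lambda^+:=c(v_+)$. We have $v^\sharp\ne v_*$, and $c$ increases as $v$ moves away from $v_*$. So the range of $v^r$ is a compact interval not containing $v_*$, and $U^r$ is smooth on $[\lambda^-,\lambda^+]$.

Fix a smooth nondecreasing $\zeta$ with $\zeta(y)=0$ for $y\le1$ and $\zeta(y)=y$ for $y\ge2$. We always assume
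\begin{equation}\label{eq:wide}
T\ge1,\qquad(\lambda^+-\lambda^-)T^{2/5}\ge5,
\end{equation}
and define
\[
U^R(t,x):=U^r(\mu(t,x)),\qquad
\mu(t,x):=\begin{cases}
\lambda^-+\dfrac\ell\tau\,\zeta\Big(\dfrac{x-\lambda^-\tau}{\ell}\Big),& 2x\le(\lambda^-+\lambda^+)\tau,\\[2mm]
\lambda^+-\dfrac\ell\tau\,\zeta\Big(\dfrac{\lambda^+\tau-x}{\ell}\Big),& 2x\ge(\lambda^-+\lambda^+)\tau.
\end{cases}
\]
Both formulas equal $x/\tau$ near the junction. If the rarefaction is absent, we put $U^R\equiv U^\sharp$.

\begin{lemma}\label{lem:rare}
We have $U^R=U^\sharp$ for $x\le\lambda^-\tau+\ell$, $\sigma''(v^R)v^R_x\ge0$, and
\begin{gather*}
|U^R-U^\sharp|\le C\tau^{-1}|x-\lambda^-\tau|,\qquad |U^R_x|+|U^R_{xx}|\le C\tau^{-1},\qquad |v^R_t+\mu v^R_x|\le C\tau^{-7/5},\\
\|v^R_t-u^R_x\|_{H^1}+\|u^R_t-\sigma(v^R)_x\|_{L^2}+\|U^R_{xx}\|_{L^2}+\|U^R_x\|_{L^4}^2\le C\tau^{-11/10}.
\end{gather*}
Moreover $\sup_x|U^R(t,x)-U^r(x/t)|\to0$ as $t\to\infty$.
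\end{lemma}

\begin{proof}
We have $0\le\mu_x\le C\tau^{-1}$, and $\mu_x$ is supported in $[\lambda^-\tau+\ell,\lambda^+\tau-\ell]$. Outside two intervals of length $\ell$, the function $\mu$ is constant or equal to $x/\tau$, so $\mu_t+\mu\mu_x=\mu_{xx}=0$ there. On these two intervals,
\[
|\mu_t+\mu\mu_x|+\ell\,|(\mu_t+\mu\mu_x)_x|\le C\ell\tau^{-2},\qquad |\mu_{xx}|\le C(\ell\tau)^{-1}.
\]
By \eqref{eq:fan},
\[
\big(v^R_t-u^R_x,\ u^R_t-\sigma(v^R)_x\big)=U^R_t+\mu U^R_x=(U^r)'(\mu)(\mu_t+\mu\mu_x),
\]
and $\sigma''(v^R)v^R_x=2\mu\mu_x$. The bounds follow, since $\ell\tau^{-2}=\tau^{-7/5}$ and $\ell^{3/2}\tau^{-2}=\tau^{-11/10}$. Finally, $|U^R-U^r(x/\tau)|\le C\ell/\tau$, and $U^r(x/\tau)-U^r(x/t)\to0$ uniformly.
\end{proof}

\subsection{Effective velocity and flux variables}
The effective velocity $h:=u-\nu(v)v_x$ satisfies $h_t=\sigma(v)_x$, because $(\nu(v)v_x)_t=(\nu(v)u_x)_x$. For a shock of speed $s$ we define
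\begin{equation}\label{eq:PQ}
P:=u-u_m+s(v-v_m),\qquad Q:=s(h-u_m)+\sigma(v)-\sigma(v_m).
\end{equation}

\begin{lemma}\label{lem:flux}
The fluxes $P,Q$ vanish on every translate of $U^S$. For every solution of \eqref{eq:sys},
\begin{equation}\label{eq:PQeq}
P_t=\big(Q+\nu(v)P_x\big)_x,\qquad Q_t=\sigma'(v)P_x .
\end{equation}
\end{lemma}

\begin{proof}
The first statement is \eqref{eq:profile}. Next, $Q+\nu(v)P_x=su+\sigma(v)+\nu(v)u_x+\mathrm{const}$, and its $x$-derivative is $sv_t+u_t=P_t$. Also $Q_t=s\sigma(v)_x+\sigma'(v)u_x=\sigma'(v)P_x$.
\end{proof}

\section{A priori estimate and proof of Theorem \ref{thm:main}}\label{sec:3}
Fix a smooth $\chi:\R\to[0,1]$ with $\chi=0$ on $(-\infty,0]$ and $\chi=1$ on $[1,\infty)$. Put $\chi_1(x):=\chi(-x)$ and $\chi_2(x):=\chi(x)$. The wave pattern is
\begin{equation}\label{eq:ansatz}
\bU=(\bv,\bu):=U_m+\sum_{i=1}^2\chi_i(x)\Big(U_i^S(\xi_i)-U_m+U_i^R(t,x)-U_i^\sharp\Big),\qquad \xi_i:=x-s_i\tau-X_i(t).
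\end{equation}
Only the forward wave appears on $x\ge0$, and only the backward wave on $x\le0$. The values of $\bv$ lie in a fixed compact subset of $I$. We write
\[
z=(\phi,\psi):=U-\bU .
\]

\subsection{Local existence}
We use the classical local theory, which is proved by iteration; see for instance \cite{MN85}.

\begin{proposition}\label{prop:local}
Let $\widehat U$ be a smooth bounded function with $\widehat U'\in H^2(\R)$. Suppose that $U_0-\widehat U\in H^1(\R)$ and that $v_0$ takes values in a compact set $I_0\subset I$. Then \eqref{eq:sys} has a unique solution on some interval $[0,t_0]$ with
\[
U-\widehat U\in C([0,t_0];H^1),\qquad u_{xx}\in L^2(0,t_0;L^2),
\]
and with $v$ in a compact subset of $I$. The time $t_0$ depends only on $\widehat U$, $I_0$ and an upper bound for $\|U_0-\widehat U\|_{H^1}$.
\end{proposition}

\subsection{Construction of shift}
Fix $\rho\in C_c^\infty(-1,1)$ with $\int\rho g\,d\xi=1$. With $\xi=x-s\tau-X(t)$, the shift of the forward shock is defined by
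\begin{equation}\label{eq:shift}
\dot X=\int_\R\rho'(\xi)P\,dx-Y,\qquad Y:=\int_\R\rho(\xi)\big(v-v^S(\xi)\big)dx,\qquad X(0)=0 .
\end{equation}
The right-hand side is continuous in $t$, and it is bounded and Lipschitz in $X$ as long as $U$ is bounded. So $X$ is a $C^1$ function on the whole interval of existence of $U$.

\subsection{A priori estimate}
For each shock that is present, let $\Omega_i(t):=\{x:|\xi_i|\le\ell/2\}$ and $g_i:=|(v_i^S)'(\xi_i)|$. For an absent shock, $\Omega_i$ is empty. Set
\[
\cD:=\|z_x\|_{L^2}^2+\sum_{i=1}^2\int_{\Omega_i}g_i|z|^2\,dx .
\]

\begin{proposition}\label{prop:apriori}
There exist positive constants $\e_1,T_1,C_0$ with the following property. Let $T\ge T_1$ satisfy \eqref{eq:wide} for each rarefaction. Let $U$ be a solution on $[0,t_1]$, with the regularity of Proposition \ref{prop:local}, such that
\begin{equation}\label{eq:boot}
\|z(t)\|_{H^1}\le\e_1,\qquad |X_1(t)|,\,|X_2(t)|\le\ell/2\qquad\text{on }[0,t_1].
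\end{equation}
Then
\begin{equation}\label{eq:apriori}
\sup_{[0,t_1]}\|z\|_{H^1}^2+\int_0^{t_1}\big(\cD+\|\psi_{xx}\|_{L^2}^2+\dot X_1^2+\dot X_2^2\big)dt\le C_0\big(\|z(0)\|_{H^1}^2+T^{-1/10}\big).
\end{equation}
The constants depend on the rarefactions only through a compact subset of $I\setminus\{v_*\}$ containing their ranges.
\end{proposition}

\subsection{Proof of Theorem \ref{thm:main} and Corollary \ref{cor:main}}
Propositions \ref{prop:local} and \ref{prop:apriori} give the global solution and \eqref{eq:mainest}; see Appendix \ref{app:A}. The limits are derived in Appendix \ref{app:B}. This proves Theorem \ref{thm:main}.

For the corollary we take $U_m=U_-$; note that \eqref{eq:RH} admits no shock with $v_m=v_*$. We apply the theorem to $U_0(\cdot-sT)$. By the last sentence of Proposition \ref{prop:apriori} and by Appendix \ref{app:A}, $\e_0$ and $T_0$ can be chosen independently of $U_+$ near $U^\sharp$, provided that \eqref{eq:wide} is required separately. By Lemma \ref{lem:shock}(2),
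\[
\big\|\bU(0,\cdot+sT)-U^S-U^R(0,\cdot+sT)+U^\sharp\big\|_{H^1}\to0\qquad\text{as }T\to\infty,
\]
uniformly in $U_+$. If $U_+=U^\sharp$, it suffices to take $T$ large.

Otherwise $\Delta:=\lambda^+-\lambda^-$ is comparable to $|U_+-U^\sharp|$, and we take $T=(5/\Delta)^{5/2}$. This is large when $\delta_*$ is small. The function $U^R(0,\cdot+sT)-U^\sharp$ agrees with $(U_+-U^\sharp)\mathbf 1_{x>0}$ outside $[0,\Delta T]$. Their $L^2$ distance is therefore at most $C\Delta(\Delta T)^{1/2}\le C\Delta^{1/4}$. Also $\|U^R_x(0)\|_{L^2}\le CT^{-1/2}$. So the hypothesis of the theorem holds if $\e_*$ and $\delta_*$ are small. We conclude by translating back, since $U^r((x+sT)/t)-U^r(x/t)\to0$ uniformly.

\subsection{Notations}
In Sections \ref{sec:4} and \ref{sec:5} we assume \eqref{eq:boot}, with $\e_1$ small and $T$ large. We denote by $C$ and $\kappa$ positive constants, large and small respectively, which do not depend on $\e_1$, $T$ or $t_1$. For a function $F$ we write $F(v|\bv):=F(v)-F(\bv)-F'(\bv)(v-\bv)$. We continue to drop the index $2$.

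\section{$L^2$-perturbation estimate}\label{sec:4}
The goal of this section is the following estimate. It includes $\phi_x$, because our entropy contains the effective velocity.

\begin{lemma}\label{lem:main}
Under the assumptions of Proposition \ref{prop:apriori},
\[
\sup_{[0,t_1]}\big(\|\phi\|_{H^1}^2+\|\psi\|_{L^2}^2\big)+\int_0^{t_1}\big(\cD+\dot X_1^2+\dot X_2^2\big)dt\le C\big(\|z(0)\|_{H^1}^2+T^{-1/10}\big).
\]
\end{lemma}

\subsection{Wave interaction estimates}
Define $F=(F_1,F_2)$ and $E=(E_1,E_2)$ by
\[
\bv_t-\bu_x=-F_1,\qquad \bu_t-\sigma(\bv)_x-(\nu(\bv)\bu_x)_x=-F_2,\qquad F=\sum_{i=1}^2\dot X_i\,\chi_i\,(U_i^S)'(\xi_i)-E .
\]

\begin{lemma}\label{lem:inter}
On $\Omega=\Omega_2$ we have $\bU=U^S(\xi)$ and $E=0$. Moreover,
\begin{equation}\label{eq:Xbound}
|\dot X|\le C\|z\|_{L^\infty}\le C\e_1,\qquad \dot X^2+Y^2\le C\cD,
\end{equation}
\begin{equation}\label{eq:off}
g\le C\tau^{-6/5},\qquad |\bU_x|+|\bU_{xx}|\le C\tau^{-1}\qquad\text{on }\R_+\setminus\Omega,
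\end{equation}
\begin{equation}\label{eq:Ebound}
\|E_1\|_{H^1}+\|E_2\|_{L^2}\le C\tau^{-11/10}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:boot}, $\Omega\subset[s\tau-\ell,s\tau+\ell]\subset[1,\infty)$. If there is also a rarefaction, then $\lambda^-=s$, so $U^R=U^\sharp$ on $\Omega$. This proves the first statement. It follows that $P=\psi+s\phi$ on $\Omega$ and $Y=\int\rho\phi\,dx$, which gives \eqref{eq:Xbound}. The bounds \eqref{eq:off} follow from Lemmas \ref{lem:shock} and \ref{lem:rare}, since $\ell^{-2}=\tau^{-6/5}$.

By symmetry it suffices to prove \eqref{eq:Ebound} on $\R_+$. On $[0,1]$ we have $U^R=U^\sharp$, and $U^S-U_m$ and its derivatives are exponentially small in $\tau$. Hence so are $E$ and $E_x$. On $[1,\infty)$ we have $E_1=v^R_t-u^R_x$ and
\[
E_2=u^R_t-\sigma(v^R)_x-\big(\sigma(\bv)-\sigma(v^S)-\sigma(v^R)\big)_x-\big((\nu(\bv)-\nu(v^S))u^S_x+\nu(\bv)u^R_x\big)_x .
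\]
Thus $E_2$ is bounded by the quantities estimated in Lemma \ref{lem:rare}, plus a constant multiple of
\[
\mathcal R:=g\,|U^R-U^\sharp|+|U^R_x|\,\big(|U^S-U^\sharp|+g\big).
\]
This term occurs only if both waves are present, and then only for $x\ge s\tau+\ell$. There $\xi\ge(x-s\tau)/2\ge\ell/2$, so
\[
\mathcal R\le C\Big(\frac1{\xi^2}\cdot\frac\xi\tau+\frac1\tau\cdot\frac1\xi\Big),\qquad \|\mathcal R\|_{L^2}\le C\tau^{-1}\ell^{-1/2}=C\tau^{-13/10}.\qedhere
\]
\end{proof}

\subsection{Relative entropy estimate}
Let $\Sigma'=\sigma$, and put
\[
\pi:=\sigma(v)-\sigma(\bv),\qquad d_1:=\nu(v)v_x-\nu(\bv)\bv_x,\qquad d_2:=\nu(v)u_x-\nu(\bv)\bu_x,\qquad k:=\psi-d_1 .
\]
So $k$ is the perturbation of the effective velocity. We use the average of the relative entropies in the variables $(v,u)$ and $(v,h)$:
\[
\eta:=\Sigma(v|\bv)+\tfrac14\psi^2+\tfrac14k^2 .
\]
Since $d_1=\nu(v)\phi_x+O(|\phi|)$, the density $\eta$ is comparable to $\phi^2+\phi_x^2+\psi^2$.

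Lemma \ref{lem:leading} below provides Lipschitz weights $a,w,m$, which are functions of $\xi$. They satisfy, for some $N_0$,
\begin{equation}\label{eq:wprop}
\begin{gathered}
0<\inf a\le\sup a<\infty,\qquad |a'|\le Cg,\qquad a=1\ \text{ on }(-\infty,-N_0],\\
w,m\ge0,\qquad \operatorname{supp}w\cup\operatorname{supp}m\subset[-N_0,N_0].
\end{gathered}
\end{equation}
We take $T$ so large that $\ell/2\ge N_0$. On $x\ge0$ we set $a(t,x):=a(\xi)$, or $a(t,x):=1$ if there is no forward shock. On $x\le0$ we use the reflected construction for the backward wave. Both definitions give $a=1$ near $x=0$. The energy of the forward shock layer is
\[
\cE_2:=\frac12\int_\R\big(w(\xi)P^2+m(\xi)Q^2\big)dx+\frac12Y^2 .
\]
Let $\cE_1$ be its backward counterpart. We put $\cE_i=0$ for an absent shock.

\begin{lemma}\label{lem:rel}
Let $F_3:=F_2-(\nu(\bv)F_1)_x$. Then $\frac{d}{dt}\int_\R a\eta\,dx=\int_\R\cA\,dx$, where
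\begin{equation}\label{eq:A}
\begin{aligned}
\cA:={}&a_t\eta-a_x\big(\pi\psi+\tfrac12\psi d_2\big)-\tfrac12a\big(d_2\psi_x+d_1\pi_x\big)\\
&+a\,\sigma(v|\bv)\,\bv_t+a\big(\pi F_1+\tfrac12\psi F_2+\tfrac12kF_3\big).
\end{aligned}
\end{equation}
Moreover,
\begin{equation}\label{eq:inner}
\begin{aligned}
\frac{d\cE_2}{dt}={}&-\int_\R\Big[\frac{s+\dot X}{2}(w'P^2+m'Q^2)+(wP)_x\big(Q+\nu(v)P_x\big)-m\,\sigma'(v)QP_x\Big]dx\\
&-Y^2+Y\dot X\int_\R\rho\,\phi_x\,dx .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
The perturbation satisfies
\begin{equation}\label{eq:pert}
\phi_t=\psi_x+F_1,\qquad \psi_t=(\pi+d_2)_x+F_2,\qquad k_t=\pi_x+F_3 .
\end{equation}
The last equation follows from $(d_1)_t=(\nu(v)v_t-\nu(\bv)\bv_t)_x=(d_2+\nu(\bv)F_1)_x$. Also $\partial_t\Sigma(v|\bv)=\pi\phi_t+\sigma(v|\bv)\bv_t$. Therefore
\[
\eta_t=\big(\pi\psi+\tfrac12\psi d_2\big)_x-\tfrac12\big(d_2\psi_x+d_1\pi_x\big)+\sigma(v|\bv)\bv_t+\pi F_1+\tfrac12\psi F_2+\tfrac12kF_3,
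\]
which gives \eqref{eq:A}. The first line of \eqref{eq:inner} follows from \eqref{eq:PQeq}. For the second line, note that $\int\rho(\xi)v^S(\xi)\,dx$ is constant in time. Hence, by \eqref{eq:shift} and $\int\rho g=1$,
\[
\dot Y=\int\rho\,\big(u_x+(s+\dot X)v_x\big)dx=-\int\rho'P\,dx+\dot X\Big(1+\int\rho\,\phi_x\,dx\Big)=-Y+\dot X\int\rho\,\phi_x\,dx .\qedhere
\]
\end{proof}

\subsection{Decomposition of the good and bad terms}
We isolate the quadratic part of \eqref{eq:A} and \eqref{eq:inner} on $\Omega$. In this subsection and the next, a prime denotes $d/d\xi$. For any $z=(\phi,\psi)\in H^1(-N,N)$, with $N\ge1$, define the linear expressions
\[
\hat d_1:=(\nu\phi)',\qquad \hat d_2:=\nu\psi'-s\nu_\xi\phi,\qquad P:=\psi+s\phi,\qquad \hQ:=s(\psi-\hat d_1)+c^2\phi,
\]
\[
Y:=\int\rho\phi\,d\xi,\qquad \Lambda:=\int\rho'P\,d\xi-Y,\qquad
\cY:=\int_{-N}^Nag\Big(c^2\phi-\frac s2\psi-\frac{c^2}{2s}(\psi-\hat d_1)\Big)d\xi .
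\]
The quadratic densities associated with the relative entropy and the flux energy are
\begin{align}
\cO&:=a'\,\cT+\frac a2\Big(\hat d_2\psi'+\hat d_1(c^2\phi)'+s(c^2)'\phi^2\Big),\label{eq:O}\\
\cI&:=\frac s2\big(w'P^2+m'\hQ^2\big)+w'P\big(\hQ+\nu P'\big)+w\nu P'^2+(w-c^2m)P'\hQ,\label{eq:I}
\end{align}
where
\[
\cT:=s\Big(\frac{c^2}2\phi^2+\frac14\psi^2+\frac14(\psi-\hat d_1)^2\Big)+c^2\phi\psi+\frac12\psi\hat d_2 .
\]
We record two identities. Both follow by expanding and using $\nu b=(s^2-c^2)/s$; the second also uses $G'=-bG$:
\begin{equation}\label{eq:T}
\cT=\frac{c^2P^2+\hQ^2}{4s}+\frac{\nu b}4(\psi^2+c^2\phi^2)+\frac12\big(\psi\hat d_2+c^2\phi\hat d_1\big),
\end{equation}
\begin{equation}\label{eq:Z}
Z:=sP-\hQ=s\big((\nu\phi)'+b\nu\phi\big)=sG\Big(\frac\phi g\Big)' .
\end{equation}

\subsection{Estimate on the leading order terms}
The next lemma is the core of the paper.

\begin{lemma}\label{lem:leading}
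There exist Lipschitz weights $a,w,m$ satisfying \eqref{eq:wprop} and a constant $\kappa_0>0$, all depending only on the profile, such that for every $N\ge N_0$ and every $z\in H^1(-N,N)$,
\begin{equation}\label{eq:leading}
\int_{-N}^N(\cO+\cI)\,d\xi+Y^2-|\Lambda\cY|\ \ge\ \kappa_0\int_{-N}^N\big(|z'|^2+g|z|^2\big)d\xi .
\end{equation}
\end{lemma}

\begin{proof}
The weights depend on the parameters
\[
\delta_1,\quad L_0,\quad \delta,\quad L_-,\quad L_1,\quad L_2,\quad K,
\]
which are fixed in this order. Here $\delta_1,\delta\in(0,1)$ are small and the others are large, with $3\le L_0<L_-$ and $L_0<L_1<L_1+1<L_2$. In this proof, $C$ and $\kappa$ do not depend on the parameters other than $\delta_1$, unless the dependence is displayed.

By Lemma \ref{lem:shock}, $G$ decreases to $0$ on $[0,\infty)$. Define $L_3$ by $G(L_3)=G(L_2)/2$, and let $N_0:=\max\{2L_-,L_3\}$. We set $w=0$ outside $[-2L_-,L_3]$, and
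\[
w:=\begin{cases}
2+\xi/L_-&\text{on }[-2L_-,-L_-],\\
1&\text{on }[-L_-,0],\\
G(0)/G&\text{on }[0,L_1+1],\\
w(L_1+1)\,\big(G(L_1+1)/G\big)^{1/8}&\text{on }[L_1+1,L_2],\\
w(L_2)\,\big(2G/G(L_2)-1\big)&\text{on }[L_2,L_3].
\end{cases}
\]
Let $\omega=0$ on $(0,L_1]$, $\omega=\xi-L_1$ on $[L_1,L_1+1]$, and $\omega=1$ elsewhere. Let $\theta$ be the continuous function that vanishes outside $[-2,2]$, is affine on $[-2,-1]$ and on $[-1,2]$, and has $\theta(-1)=1$. We set
\[
m:=w\Big(\frac{\omega}{c^2}+\frac{1-\omega}{s^2}\Big)-\delta_1\theta .
\]
This function is Lipschitz because $c=s$ at $\xi=0$, and it is nonnegative for small $\delta_1$. Finally,
\[
a:=\begin{cases}
1-(1-\delta)w&\text{for }\xi\le-L_-,\\
\delta&\text{for }-L_-\le\xi\le L_0,\\
\delta\exp\int_{L_0}^\xi r&\text{for }\xi\ge L_0,
\end{cases}
\qquad\text{where }\ r:=\min\Big\{\frac b5,\,Kg\Big\}.
\]
Then $a\ge\delta$, and \eqref{eq:wprop} holds since $g$ is integrable. The last parameter $K$ will be so large that $r=b/5$ on $[L_0,L_3]$. Thus
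\begin{equation}\label{eq:agrowth}
a\le\delta\,\big(G(L_0)/G\big)^{1/5}\quad\text{on }[L_0,\infty),\qquad\text{with equality on }[L_0,L_3].
\end{equation}

Let $\cI_c$ and $\cI_s$ denote \eqref{eq:I} with $m$ replaced by $w/c^2$ and by $w/s^2$. For $\xi\neq0$,
\begin{equation}\label{eq:Isplit}
\cI=\omega\cI_c+(1-\omega)\cI_s+\frac s2\omega'w\Big(\frac1{c^2}-\frac1{s^2}\Big)\hQ^2+\delta_1\Big(-\frac s2\theta'\hQ^2+c^2\theta P'\hQ\Big).
\end{equation}
The third term is nonnegative. We have
\begin{equation}\label{eq:Ic}
\cI_c=w'\,\Phi+w\Big(\nu P'^2+\frac s2(c^{-2})'\hQ^2\Big),\qquad \Phi:=\frac s2\Big(P^2+\frac{\hQ^2}{c^2}\Big)+P\hQ+\nu PP' .
\end{equation}
On $[0,L_1+1]$ we have $w'=bw$, $\nu b=s\alpha$ and $0\le\alpha<1$. With $q:=sP+\hQ$, this gives
\begin{equation}\label{eq:Is}
\begin{aligned}
\cI_s&=w\Big(\frac b{2s}q^2+\nu bPP'+\nu P'^2+\alpha P'\hQ\Big)\\
&=w\Big(\nu P'^2+\alpha P'q+\frac{\alpha}{2\nu}q^2\Big)\ge w\Big(\frac\nu4P'^2+\frac\alpha{6\nu}q^2\Big).
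\end{aligned}
\end{equation}

\medskip
\noindent$\bullet$ (The core.) On $[-L_-,0]$ we have $\cI_c=\nu P'^2+\frac s2(c^{-2})'\hQ^2$, and $(c^{-2})'>0$ by Lemma \ref{lem:shock}(2). The last term of \eqref{eq:Isplit} is at least $-C\delta_1(P'^2+\hQ^2)$ on $[-2,-1]$. It is at least $\delta_1(\frac s{12}\hQ^2-CP'^2)$ on $[-1,2]$. We fix $\delta_1$ small. Then, by \eqref{eq:Is},
\begin{equation}\label{eq:Ipos}
\cI\ge0\quad\text{on }[-L_-,L_1],
\end{equation}
and on $[-L_0,L_0]$,
\[
\cI\ge\kappa(L_0)\big(P'^2+\hQ^2\,\mathbf 1_{\xi\le2}+q^2\,\mathbf 1_{\xi\ge1}\big).
\]
Put $\mathcal C:=\int_{-L_0}^{L_0}\cI\,d\xi+Y^2$. Since $sP=q-\hQ$, the quantity $\mathcal C$ controls $\int_1^2P^2$. Through $P'$ it then controls $\int_{-L_0}^{L_0}P^2$, and hence also $\int_{-L_0}^{L_0}\hQ^2$. By \eqref{eq:Z} it controls the oscillation of $\phi/g$ on $[-L_0,L_0]$. The average $\int\rho g\,(\phi/g)$ equals $Y$, and $\psi=P-s\phi$. We conclude that
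\begin{equation}\label{eq:core}
\int_{-L_0}^{L_0}|z|^2\,d\xi+\Lambda^2\le C(L_0)\,\mathcal C .
\end{equation}

\medskip
\noindent$\bullet$ (The relative entropy for $\xi\ge L_0$.) Here $a'=ra$. We insert \eqref{eq:T} into \eqref{eq:O} and use Lemma \ref{lem:shock}(1):
\begin{align*}
\frac{\cO}a={}&\frac\nu2\Big(\psi'^2+r\psi\psi'+\frac{rb}2\psi^2\Big)+\frac{\nu c^2}2\Big(\phi'^2+r\phi\phi'+\frac{rb}2\phi^2\Big)\\
&+r\,\frac{c^2P^2+\hQ^2}{4s}+\frac s2(c^2)'\phi^2+O\big(g|z||z'|+(g^2+rg)|z|^2\big).
\end{align*}
Since $0\le r\le b/5$, the first line is at least $\kappa(|z'|^2+rb|z|^2)$. Recall that $g/b\to0$. Given $K_0\ge1$, we therefore have $r\ge K_0g$ on $[L_0,\infty)$ if $L_0$ is large and $K\ge K_0$. In particular $g^2\le rg$, and the $O$-term is absorbed by the first line for large $L_0$.

If the shock is not sonic, $b$ is bounded below, and $|(c^2)'|\phi^2\le Cg\phi^2$ is absorbed by $rb|z|^2$ for a fixed large $K_0$. If it is sonic, then $(c^2)'\ge\kappa g$, and $g\psi^2\le2rP^2+2s^2g\phi^2$. In both cases,
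\begin{equation}\label{eq:right}
\cO\ge\kappa a\Big(|z'|^2+r(P^2+\hQ^2)+(rb+g)|z|^2\Big)\qquad\text{for }\xi\ge L_0 .
\end{equation}

\medskip
\noindent$\bullet$ (Removal of the flux energy on the right.) On $[L_1,L_2]$ we have $w'=\vartheta bw$ with $\vartheta\in\{1,\frac18\}$. Put $\tilde q:=\hQ+c^2P/s$. Then \eqref{eq:Ic} becomes
\[
\frac{\cI_c}w=\frac{\vartheta bs}{2c^2}\,\tilde q^2+\nu\Big(P'^2+\vartheta bPP'+\frac\vartheta2b^2P^2\Big)+\frac s2(c^{-2})'\hQ^2 .
\]
The middle term is nonnegative. Since $(1+c^2/s^2)\hQ=\tilde q-c^2Z/s^2$, the last term is at least $-Cg(\tilde q^2+Z^2)$. For large $L_0$ the term $Cg\tilde q^2$ is absorbed by the first term. Moreover $wG\le G(0)$, so $wg\le C$. Using \eqref{eq:Isplit}, \eqref{eq:Is} and \eqref{eq:Z}, we get
\[
\cI\ge-CZ^2\ge-C\big(\phi'^2+b^2\phi^2\big)\qquad\text{on }[L_1,L_2].
\]
On $[L_2,L_3]$ we have $w\le w(L_2)$ and $|w'|\le2w(L_2)b$. Hence, by \eqref{eq:Ic},
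\[
\cI\ge-Cw(L_2)\big(|z'|^2+b(P^2+\hQ^2)\big)\qquad\text{on }[L_2,L_3].
\]
We compare these bounds with \eqref{eq:right}, in which $r=b/5$. For given $L_0$ and $\delta$, \eqref{eq:agrowth} shows that $a(L_1)\to\infty$ as $L_1\to\infty$. For given $L_1$, we have $w(L_2)/a(L_2)\to0$ as $L_2\to\infty$, because $\frac18<\frac15$. Also $a$ is increasing on $[L_0,\infty)$. So we can choose $L_1$, then $L_2$, then $K$, in such a way that $\cI\ge-\frac12\cO$ on $[L_1,L_3]$. Together with \eqref{eq:Ipos} and \eqref{eq:right}, this yields
\begin{equation}\label{eq:right2}
\cO+\cI\ge\kappa a\big(|z'|^2+g|z|^2\big)\qquad\text{for }\xi\ge L_0 .
\end{equation}

\medskip
\noindent$\bullet$ (Exchange of the two energies on the left.) For all $\xi\le L_0$, \eqref{eq:O} gives
\begin{equation}\label{eq:Obasic}
\cO\ge a'\cT+\kappa a|z'|^2-Cag|z|^2 .
\end{equation}
In this range $a'$ vanishes outside $[-2L_-,-L_-]$. On that interval, \eqref{eq:Ic} and $(c^{-2})'>0$ give
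\[
a'\cT+\cI\ge\frac1{L_-}\big(\Phi-(1-\delta)\cT\big).
\]
Put $z_\pm:=\psi\pm c\phi$. Then $\hQ\pm cP=(s\pm c)z_\pm+O(|z'|+g|z|)$. Hence, up to errors $O(|z||z'|+|z'|^2+g|z|^2)$,
\[
\cT=\frac14\sum_\pm(s\pm c)z_\pm^2,\qquad \Phi=\frac1{4c^2}\sum_\pm(s\pm c)^3z_\pm^2 .
\]
Up to the same errors,
\begin{equation}\label{eq:exchange}
\Phi-\cT=\frac s{4c^2}\Big((c+s)(2c+s)\,z_+^2+(c-s)(2c-s)\,z_-^2\Big).
\end{equation}
This form is uniformly positive, since $c-s\ge\kappa$ for $\xi\le-1$. For small $\delta$ and large $L_-$ we obtain $\Phi-(1-\delta)\cT\ge-C|z'|^2$ on $[-2L_-,-L_-]$. We take $L_-$ so large that $C/L_-$ is small compared with $\delta\le a$, and that $e^{-\gamma L_-}\le\delta$. Then \eqref{eq:Obasic} and \eqref{eq:Ipos} give
\begin{equation}\label{eq:left}
\cO+\cI\,\mathbf 1_{\xi<-L_0}\ge\kappa a|z'|^2-Cag|z|^2\qquad\text{for }\xi\le L_0 .
\end{equation}

\medskip
\noindent$\bullet$ (The shift term and conclusion.) By the choice of $L_-$ and Lemma \ref{lem:shock}(2), $ag\le C\delta e^{-\gamma|\xi|}$ for $\xi\le0$. By \eqref{eq:agrowth}, $ag\le C\delta g^{4/5}$ for $\xi\ge0$, and $g^{4/5}\le C(1+\xi)^{-8/5}$ is integrable. Hence $\int_\R ag\le C\delta$. For every $\kappa'>0$ we deduce
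\begin{equation}\label{eq:shiftterm}
|\Lambda\cY|\le C|\Lambda|\int_{-N}^Nag\big(|z|+|z'|\big)\le\kappa'\int_{-N}^Nag\big(|z|^2+|z'|^2\big)+C(\kappa')\,\delta\Lambda^2 .
\end{equation}
For $-N\le\xi\le-1$ we have $|z(\xi)|^2\le2\int_{-1}^0|z|^2+2|\xi|\int_{-N}^0|z'|^2$. Since $a\ge\delta$, it follows that
\begin{equation}\label{eq:tail}
\int_{-N}^{L_0}ag|z|^2\le C\delta\int_{-L_0}^{L_0}|z|^2+Ce^{-\gamma L_0/2}\int_{-N}^0a|z'|^2 .
\end{equation}
We combine \eqref{eq:right2}, \eqref{eq:left} and \eqref{eq:shiftterm} with a fixed small $\kappa'$. The left-hand side of \eqref{eq:leading} is then at least
\[
\mathcal C+\kappa\int_{-N}^Na\big(|z'|^2+g|z|^2\big)-C\int_{-N}^{L_0}ag|z|^2-C\delta\Lambda^2 .
\]
By \eqref{eq:tail} and \eqref{eq:core}, the last two terms are bounded in absolute value by
\[
C(L_0)\,\delta\,\mathcal C+Ce^{-\gamma L_0/2}\int_{-N}^Na|z'|^2 .
\]
We fix $L_0$ large, then $\delta$ small, and then $L_-,L_1,L_2,K$ as described above. Since $a\ge\delta$, \eqref{eq:leading} follows.
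\end{proof}

\subsection{Estimate on the remaining terms}
The weights are now fixed, and constants may depend on them. In what follows, $\cO,\cI,\cY$ are evaluated on the perturbation, with $N=\ell/2$. Then $\Lambda=\dot X$ by \eqref{eq:shift}.

\begin{lemma}\label{lem:rem}
We have
\begin{align}
\int_\Omega\cA\,dx+\frac{d\cE_2}{dt}&\le-\int_{-N}^N(\cO+\cI)\,d\xi-Y^2+\Lambda\cY+C\e_1\cD,\label{eq:rem1}\\
\int_{\R_+\setminus\Omega}\cA\,dx&\le-\kappa\int_{\R_+\setminus\Omega}|z_x|^2\,dx+C\e_1\cD+C\tau^{-11/10}.\label{eq:rem2}
\end{align}
\end{lemma}

\begin{proof}
\noindent$\bullet$ (Estimate on $\Omega$.) By Lemma \ref{lem:inter}, on $\Omega$ we have $a_t=-(s+\dot X)a'$, $\bv_t=-(s+\dot X)g$, $\bu_x=-sg$, and
\[
F_1=\dot Xg,\qquad F_2=-s\dot Xg,\qquad F_3=-\dot X(sg+G')=-\frac{c^2}s\dot Xg .
\]
Taylor's formula gives
\begin{gather*}
|d_1-\hat d_1|+|d_2-\hat d_2|+|\pi_x-(c^2\phi)'|\le C|\phi|\big(|z'|+g|\phi|\big),\qquad |\pi-c^2\phi|\le C\phi^2,\\
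\big|\Sigma(v|\bv)-\tfrac12c^2\phi^2\big|\le C|\phi|^3,\qquad \big|g\,\sigma(v|\bv)-\tfrac12(c^2)'\phi^2\big|\le Cg|\phi|^3 .
\end{gather*}
We insert these into \eqref{eq:A}, and use $|a'|\le Cg$ and $|\phi|+|\dot X|\le C\e_1$. The result is
\[
\Big|\int_\Omega\cA\,dx+\int_{-N}^N\cO\,d\xi-\dot X\cY\Big|\le C\e_1\int_\Omega\big(|z'|^2+g|z|^2\big)dx .
\]
Since $Q$ vanishes on the profile, $Q=sk+\pi=\hQ+O(|\phi|(|\phi|+|\phi'|))$ on $\Omega$. The weights $w,m$ are supported in $[-N_0,N_0]$, where $g$ is bounded below. So the integral in the first line of \eqref{eq:inner} differs from $\int\cI\,d\xi$ by at most $C\e_1\cD$. The last term of \eqref{eq:inner} is at most $C\e_1\cD$, by \eqref{eq:Xbound}. This proves \eqref{eq:rem1}.

\medskip
\noindent$\bullet$ (Estimate outside $\Omega$.) We estimate the terms of \eqref{eq:A} on $\R_+\setminus\Omega$ in turn. By \eqref{eq:off}, $|a_t|+|a_x|\le C\tau^{-6/5}$. So the first two terms contribute at most $C\tau^{-6/5}\|z\|_{H^1}^2$. For the third term,
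\[
d_2\psi_x+d_1\pi_x\ge\kappa|z_x|^2-C|\bU_x|^2\phi^2\ge\kappa|z_x|^2-C\tau^{-2}\phi^2 .
\]
For the fourth term, Lemma \ref{lem:rare} and \eqref{eq:off} give $\bv_t=-\mu v^R_x+O(\tau^{-6/5})$, with $\mu>0$. On the support of $v^R_x$ we have $|\bv-v^R|\le C/\ell$ and $|v-\bv|\le C\e_1$. So $v$ and $\bv$ lie on the same side of $v_*$ as $v^R$. Thus $\sigma(v|\bv)$ has the sign of $\sigma''(v^R)$, and $\sigma(v|\bv)v^R_x\ge0$. Therefore
\[
\sigma(v|\bv)\,\bv_t\le C\tau^{-6/5}\phi^2 .
\]
For the last term we use \eqref{eq:Ebound} and $\|g\|_{L^2(|\xi|\ge\ell/2)}\le C\ell^{-3/2}=C\tau^{-9/10}$. Its integral is at most
\[
C\|z\|_{H^1}\big(\tau^{-11/10}+|\dot X|\,\tau^{-9/10}\big)\le C\e_1\dot X^2+C\tau^{-11/10}.
\]
With \eqref{eq:Xbound}, this proves \eqref{eq:rem2}.
\end{proof}

\subsection{Proof of Lemma \ref{lem:main}}
Put
\[
\cE:=\int_\R a\eta\,dx+\cE_1+\cE_2 .
\]
By \eqref{eq:wprop} and the formulas for $P$ and $Q$ on $\Omega$, $\cE$ is comparable to $\|\phi\|_{H^1}^2+\|\psi\|_{L^2}^2$. The expressions $\eta$ and $\cA$ are invariant under \eqref{eq:mirror}. So Lemmas \ref{lem:leading} and \ref{lem:rem} also apply to the backward wave on $\R_-$. Adding the estimates on the two half-lines, we find
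\[
\frac{d\cE}{dt}+\kappa\cD\le C\e_1\cD+C\tau^{-11/10}.
\]
We take $\e_1$ small, integrate in time, and use \eqref{eq:Xbound}. This proves Lemma \ref{lem:main}.

\section{Estimate on the $H^1$-perturbation}\label{sec:5}
It remains to estimate $\psi_x$.

\begin{lemma}\label{lem:high}
Under the assumptions of Proposition \ref{prop:apriori},
\begin{align}
\frac d{dt}\|\psi_x\|_{L^2}^2+\kappa\|\psi_{xx}\|_{L^2}^2&\le C\big(\cD+\tau^{-2}\big),\label{eq:high1}\\
\Big|\frac d{dt}\|z_x\|_{L^2}^2\Big|&\le C\big(\cD+\|\psi_{xx}\|_{L^2}^2+\tau^{-2}\big).\label{eq:high2}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{eq:pert}, $\psi_t=\nu(v)\psi_{xx}+H$, where
\[
|H|\le C\Big(|z_x|+|\phi_x||\psi_x|+\big(|\bU_x|+|\bU_{xx}|\big)|\phi|\Big)+|F_2| .
\]
On $\Omega_i$ we have $|\bU_x|+|\bU_{xx}|\le Cg_i$, and elsewhere we have \eqref{eq:off}. By \eqref{eq:Xbound} and \eqref{eq:Ebound},
\[
\|F_1\|_{H^1}^2+\|F_2\|_{L^2}^2\le C\big(\cD+\tau^{-2}\big).
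\]
Also $\|\phi_x\psi_x\|_{L^2}^2\le C\e_1^2\|\psi_x\|_{L^2}\|\psi_{xx}\|_{L^2}$. Hence
\[
\|H\|_{L^2}^2\le C\big(\cD+\tau^{-2}\big)+C\e_1^2\|\psi_{xx}\|_{L^2}^2 .
\]
Both claims now follow from the identities
\[
\frac12\frac d{dt}\|\psi_x\|_{L^2}^2=-\int_\R\psi_{xx}\big(\nu(v)\psi_{xx}+H\big)dx,\qquad
\frac12\frac d{dt}\|\phi_x\|_{L^2}^2=\int_\R\phi_x\big(\psi_{xx}+(F_1)_x\big)dx .\qedhere
\]
\end{proof}

Integrating \eqref{eq:high1} and using Lemma \ref{lem:main} gives \eqref{eq:apriori}. The rarefactions have entered only through Lemma \ref{lem:rare} and through the distance of their ranges from $v_*$. Under \eqref{eq:wide}, the constants in that lemma depend only on upper bounds for $\lambda^+$ and for the derivatives of $U^r$. This completes the proof of Proposition \ref{prop:apriori}.

\appendix

\section{Global existence of perturbed solution}\label{app:A}
Choose $\e_0<\e_1$ and $T_0\ge T_1$ such that
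\[
C_0\big(\e_0^2+T_0^{-1/10}\big)\le\min\Big\{\frac{\e_1^2}4,\frac1{16}\Big\}.
\]
Let $T\ge T_0$ satisfy \eqref{eq:wide} for each rarefaction. For a fixed Riemann solution this is ensured by enlarging $T_0$. Proposition \ref{prop:local}, with $\widehat U=\bU(0,\cdot)$, gives a local solution. The map $t\mapsto\bU(t,\cdot)-\bU(0,\cdot)$ is continuous with values in $H^1$, so \eqref{eq:boot} holds for a short time.

Let $t^*$ be the supremum of the times $t_1$ such that the solution exists and satisfies \eqref{eq:boot} on $[0,t_1]$. For $t<t^*$, Proposition \ref{prop:apriori} gives
\[
\|z(t)\|_{H^1}\le\frac{\e_1}2,\qquad |X_i(t)|\le\sqrt t\,\Big(\int_0^t\dot X_i^2\Big)^{1/2}\le\frac{\sqrt t}4\le\frac\ell4 .
\]
Suppose $t^*<\infty$. Then $\|U-\widehat U\|_{H^1}$ stays bounded on $[0,t^*)$, and $v$ stays in a compact subset of $I$. By Proposition \ref{prop:local} the solution extends past $t^*$, and by continuity so does \eqref{eq:boot}. This contradicts the definition of $t^*$. Hence $t^*=\infty$, and \eqref{eq:apriori} holds for every $t_1$. In particular \eqref{eq:mainest} holds.

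\section{Time-asymptotic behavior}\label{app:B}
By \eqref{eq:apriori} and \eqref{eq:high2}, the function $t\mapsto\|z_x\|_{L^2}^2$ and its derivative are integrable on $(0,\infty)$. So it tends to zero, and
\[
\|z\|_{L^\infty}^2\le2\|z\|_{L^2}\|z_x\|_{L^2}\to0 .
\]
By \eqref{eq:Xbound}, $\dot X_i\to0$. For $t>t'$ we have $|X_i(t)|\le|X_i(t')|+\sqrt t\,\|\dot X_i\|_{L^2(t',\infty)}$. Letting $t\to\infty$ and then $t'\to\infty$ shows that $X_i(t)/\sqrt t\to0$.

Finally, dropping the factors $\chi_i$ in \eqref{eq:ansatz} changes $\bU$ by an amount that is exponentially small in $\tau$, by Lemma \ref{lem:shock}(2). Replacing $U_i^R$ by $U_i^r(x/t)$ changes it by an amount that tends to zero uniformly, by Lemma \ref{lem:rare}. This proves \eqref{eq:conv}.

\end{document}
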